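\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\nn}{\mathbf n}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[The Boltzmann equation in moving containers]{The Boltzmann equation with specular boundary condition in moving containers: global solutions and heating laws}
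\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the hard-sphere Boltzmann equation in a container whose wall reflects specularly and undergoes deformations of arbitrary amplitude, in the presence of a time-dependent potential. The driving is not assumed to die out. If the gas is initially close to a Maxwellian and hot relative to the driving, we construct a unique global solution. For periodic driving we classify its long-time behavior. Either the temperature grows like $t^2$, $t^{2/3}$ or $t^{2/5}$, with a constant given by a formula of Green--Kubo type, or the solution converges exponentially to an explicit periodic Maxwellian. We also derive the adiabatic law and its first irreversible correction. The containers are of finite type, need not be convex, and have no axis of symmetry.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

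A dilute gas of hard spheres which fills a container $\Omega(t)\subset\R^3$ and feels an external potential $\Phi(t,x)$ is described by a density $F(t,x,v)\ge0$ solving the \emph{Boltzmann equation}
\begin{equation}\label{B}
\T F:=\p_tF+v\cdot\nabla_xF-\nabla_x\Phi\cdot\nabla_vF=Q(F,F),\qquad F(0)=F_0 .
\end{equation}
Here $Q(F,G)=Q_+(F,G)-\nu[F]G$, where
\[
Q_+(F,G)=\int_{\R^3}\int_{\mathbb S^2}|(v-u)\cdot\omega|\,F(u')G(v')\dd\omega\dd u,\qquad \nu[F]=2\pi\int_{\R^3}|v-u|F(u)\dd u,
\]
and $v'=v-[(v-u)\cdot\omega]\omega$, $u'=u+[(v-u)\cdot\omega]\omega$. If the wall has velocity $W$ and outward normal $\nn$, the \emph{specular reflection boundary condition} reads
\begin{equation}\label{BC}
F(t,x,v)=F(t,x,R_{t,x}v),\qquad R_{t,x}v=v-2[(v-W)\cdot\nn]\,\nn,\qquad x\in\p\Omega(t).
\end{equation}

When the wall is at rest and $\Phi$ does not depend on time, the energy is conserved and one expects relaxation to a Maxwellian. Near equilibrium this was announced by Shizuta and Asano \cite{SA}. It was proved by Guo \cite{Guo} in analytic strictly convex domains and by Kim and Lee \cite{KL} in $C^3$ strictly convex domains. Certain non-convex cylinders and tori of revolution were treated in \cite{KL2,KKL}. Kim and Lee also allow a small time-dependent potential. They require it to converge exponentially fast, so that little energy ever enters the gas, and they show that $F$ stays near the initial equilibrium.

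This paper concerns driving that never stops. A specular wall is a perfect thermal insulator, so the work done on the gas cannot leave, and there is no fixed Maxwellian about which to linearize. Two questions arise: does the solution exist for all time, and how fast does the gas heat up?

The existing results on driven gases avoid this situation. In the whole space, periodic forcing produces time-periodic solutions \cite{LLZZ,DNY}. Chang, Duan and Liu \cite{CDL} treat a one-dimensional piston with diffuse walls, which absorb heat. Yin and Zhao \cite{YZ} perturb an explicit Maxwellian in an expanding ball. The closest results on unbounded heating concern homoenergetic flows, for which the equation is spatially homogeneous and has no boundary. There the temperature of sheared hard spheres grows like $t^2$ \cite{JNV,Ke,DuL}. For a single particle in a moving billiard the analogous phenomenon is Fermi acceleration \cite{Fe}, whose occurrence and rate depend on fine dynamical properties of the table \cite{GRT}. We show that for a Boltzmann gas the rate is decided by the kinematics of the driving alone.

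We fix a family of containers $\Omega_q=\chi(q,\Omega_0)$, where $q$ ranges over a compact set $\mathcal Q\subset\R^d$. Here $\Omega_0$ is a bounded connected $C^3$ domain, and the $\chi(q,\cdot)$ are diffeomorphisms of $\R^3$, jointly smooth for $q$ near $\mathcal Q$. The shapes may differ by any amount. We assume that for each $q\in\mathcal Q$:
\begin{itemize}
\item[(H1)] either $\Omega_q$ is convex with positive curvatures, or $\p\Omega_q$ is $C^\infty$ and no straight line is tangent to it to infinite order;
\item[(H2)] no nonzero field $\varpi\times x+x_0$ is tangent to $\p\Omega_q$, that is, $\Omega_q$ has no axis of symmetry.
\end{itemize}
Every bounded real analytic domain, of any shape or topology, satisfies (H1).

A path $q(t)$ in $\mathcal Q$ determines $\Omega(t)=\Omega_{q(t)}$ and the field $W$, through $W(t,\chi(q(t),y))=\frac{\mathrm d}{\mathrm dt}\chi(q(t),y)$. We fix the total mass $m>0$ and put
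\[
\ell(t)=|\Omega(t)|^{1/3},\qquad \alpha=\dot\ell/\ell,\qquad \mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2},\qquad \mu_q=m\mu/|\Omega_q| .
\]
We write $\la v\ra=(1+|v|^2)^{1/2}$, and $\iint$ for the integral over $\Omega(t)\times\R^3$. Norms of potentials and vector fields are taken over a fixed ball containing all the $\overline{\Omega_q}$. Solutions are mild solutions, as defined in Section \ref{S2}.

\begin{theorem}\label{T1}
Assume (H1), (H2) and let $k>7$. There are $\delta_0,C>0$ such that the following holds for $\delta\le\delta_0$. Let $q\in C^2([0,\infty);\mathcal Q)$, let $\Phi,\nabla_x\Phi,\nabla_x^2\Phi$ be continuous, and suppose
\begin{gather}
\sup_{t\ge0}\big(|\dot q|+|\ddot q|+\|\Phi(t)\|_{C^2}\big)\le\delta,\label{small}\\
F_0\ge0,\qquad \iint F_0=m,\qquad \|\la v\ra^k(F_0-\mu_{q(0)})\|_\infty\le\delta.\label{data}
\end{gather}
Then \eqref{B}--\eqref{BC} has a global solution $F\ge0$. It is unique among solutions for which $\la v\ra^kF$ is bounded on bounded time intervals. The temperature $\theta(t)=\frac1{3m}\iint|v-W|^2F$ satisfies $\theta\ge1/C$, and for all $t\ge0$
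\begin{equation}\label{close}
\Big\|\Big\la\frac{v-W}{\sqrt\theta}\Big\ra^k\Big\{\theta^{3/2}F(t)-\mu_{q(t)}\Big(\frac{v-W}{\sqrt\theta}\Big)\Big\}\Big\|_\infty\le\frac{C\delta}{\sqrt{\theta(t)}} .
\end{equation}
\end{theorem}

For any $\theta_*>0$ and $t_*$, the problem is invariant under the scaling
\begin{equation}\label{scale}
F\mapsto\theta_*^{3/2}F\big(t_*+\tfrac t{\sqrt{\theta_*}},x,\sqrt{\theta_*}\,v\big),\qquad q\mapsto q\big(t_*+\tfrac t{\sqrt{\theta_*}}\big),\qquad \Phi\mapsto\theta_*^{-1}\Phi\big(t_*+\tfrac t{\sqrt{\theta_*}},x\big).
\end{equation}
Hence \eqref{small} is only a condition on the initial temperature. \emph{Any} driving for which the left side of \eqref{small} is finite is covered, provided that the gas is hot enough at the start. The same applies to the next theorem.

To describe the long-time behavior we need two definitions. First, let $P(x,v)$ be a polynomial of degree at most two in $v$, with continuous coefficients, orthogonal to $1$ and $|v|^2$ in $L^2(\Omega_q\times\R^3;\mu_q)$. We show in Lemma \ref{GK} that the stationary problem
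\begin{equation}\label{cell}
v\cdot\nabla_xf_P-Q(\mu_q,f_P)-Q(f_P,\mu_q)=P\mu_q\quad\text{in }\Omega_q,\qquad \iint f_P=\iint|v|^2f_P=0,
\end{equation}
with specular reflection at the resting wall, has a unique solution, and that
\[
\G_q(P):=\frac1m\iint Pf_P\ge0 .
\]

Second, call $\alpha_0x+\varpi\times x+x_0$ a \emph{similarity field}. By (H2) and the divergence theorem, no nonzero similarity field is tangent to $\p\Omega_q$. We call the motion \emph{self-similar} if for each $t$ there is a similarity field $B(t,\cdot)$, necessarily unique, with $B\cdot\nn=W\cdot\nn$ on the wall. The container is then only translated, rotated and dilated. In this case we write $B=\alpha x+\varpi(t)\times x+x_0(t)$ and $D_t=\p_t+B\cdot\nabla$, and we define $J$, $\Psi$ and $\psi$ by
\begin{equation}\label{eff}
J=\ell^2\varpi,\qquad \nabla\Psi=\nabla\Phi+D_tB-\ell^{-2}\dot J\times x,\qquad \psi=\ell^{-2}D_t(\ell^2\Psi).
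\end{equation}
The definition of $\Psi$ makes sense because $\operatorname{curl}D_tB=2\ell^{-2}\dot J$. We normalize it by $\Psi(t,0)=\Phi(t,0)$. It is the potential felt in the frame of the container.

\begin{theorem}\label{T2}
In addition to the hypotheses of Theorem \ref{T1}, let $q$ and $\Phi$ be $T_0$-periodic, with $\dddot q$ and $\p_t\Phi$ continuous and bounded by $\delta$. If $\delta$ is small, independently of $T_0$, then exactly one of the following holds.
\begin{itemize}
\item[(A)] The motion is not self-similar. Then $\ell^2\theta\sim(\kappa_2t)^{2}$ as $t\to\infty$.
\item[(B)] The motion is self-similar and $J$ is not constant. Then $\ell^2\theta\sim(\kappa_1t)^{2/3}$.
\item[(C)] The motion is self-similar, $J$ is constant, and $\psi(t,\cdot)$ is not constant on $\Omega(t)$ for some $t$. Then $\ell^2\theta\sim(\kappa_0t)^{2/5}$.
\item[(D)] None of the above. Then $\|\la v\ra^k(F-M)(t)\|_\infty\le C\delta e^{-\lambda t}$ for some $\lambda>0$. Here $M$ is a periodic solution, namely $\exp\{-\beta\ell^2(\frac12|v-B|^2+\Psi)\}$ normalized to have mass $m$, with a constant $\beta>0$.
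\end{itemize}
In cases (A), (B), (C), with $j=2,1,0$ respectively, the constant is
\begin{equation}\label{kappa}
\kappa_j=\frac{5-2j}{3T_0}\int_0^{T_0}\ell(t)^{5-2j}\,\G_{q(t)}\big(P_j(t)\big)\dd t>0,
\end{equation}
where
\begin{equation}\label{Pj}
P_2=\alpha|v|^2-v\cdot(v\cdot\nabla)W,\qquad P_1=-\ell^{-2}\,v\cdot(\dot J\times x),\qquad P_0=\psi-\frac1{|\Omega(t)|}\int_{\Omega(t)}\psi\dd x.
\end{equation}
\end{theorem}

Thus every periodic change of shape heats the gas like $t^2$, however small it is and whether or not the billiard is chaotic. A rigid container that is twisted back and forth gives $t^{2/3}$. A rigid container that is shaken without rotation gives $t^{2/5}$ when $\Phi=0$. So does a container at rest under any periodic potential force that really depends on time. Uniform rotation with $\Phi=0$ belongs to case (D), as does the static problem. The constants $\kappa_j$ depend on $F_0$ only through its mass.

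For slow driving we obtain the adiabatic law $\theta|\Omega|^{2/3}=\mathrm{const}$ and the entropy produced along the way. Since $P_2$ is linear in $\dot q$, the expression $G_q(\dot q):=\G_q(P_2)$ is a quadratic form in $\dot q$.

\begin{theorem}\label{T3}
Assume (H1), (H2). Let $\Phi=0$, $\bar q\in C^2([0,1];\mathcal Q)$, $q(t)=\bar q(\e t)$ and $F_0=\mu_{\bar q(0)}$. Then, as $\e\to0$, uniformly for $s\in[0,1]$,
\[
\log\Big(\frac{|\Omega_{\bar q(s)}|}{|\Omega_{\bar q(0)}|}\,\theta(s/\e)^{3/2}\Big)=\e\int_0^s\Big(\frac{|\Omega_{\bar q(r)}|}{|\Omega_{\bar q(0)}|}\Big)^{1/3}G_{\bar q(r)}\big(\bar q'(r)\big)\dd r+o(\e).
\]
Moreover $G_q(\dot q)\ge0$, with equality if and only if $W\cdot\nn$ is the normal component of a similarity field.
\end{theorem}

The form $G$ is the kinetic counterpart of the friction tensor of linear response theory \cite{SC}. For quasi-static limits of stochastic particle systems see \cite{DMO}.

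We note the limits of these results. The constants $\delta_0$ and $\lambda$ come from a compactness argument and are not explicit. Axis-symmetric containers, which \cite{KL} allows, are excluded, because the linearized problem then has an extra neutral mode. The scaling \eqref{scale} is special to hard spheres.

\subsection{$L^\infty$-control by freezing and triple iteration}
A moving wall changes the speed of a fast particle at a rate proportional to $|v|$. Collisions cannot compensate for this in a Gaussian weight, so we use polynomial weights, with collision estimates of the kind found in \cite{AEP,GMM,BG}. Flattening the wall would produce terms containing $\nabla_vF$, which we do not control. Instead we compare with a frozen container by compactness, in the spirit of the contradiction argument of \cite{Guo}. The key point, Lemma \ref{compact}, is that for nearly frozen containers weak convergence of solutions to zero implies uniform convergence.

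As in \cite{Vid,Guo,KL}, this is proved by iterating the Duhamel formula and changing variables from velocity to position. Kim and Lee observed that the relevant Jacobian is a polynomial in time, and they introduced a third iteration. We show that this polynomial never vanishes identically, by the classical fact that a pencil of rays is Lagrangian. In a non-convex container a set of rays of positive measure from a single point may graze the wall. We use the third iteration to move away from such points. Lemma \ref{noacc} is due in substance to Melrose and Sj\"ostrand \cite{MS}, and some hypothesis like (H1) is needed for it \cite{Ha}. Sard-type arguments for rays appear in \cite{St}.

\subsection{Adapted Maxwellians and the entropy identity}
We compare $F$ with a Maxwellian $M\propto e^{-h/\theta}$, where $h=\frac12|v-U|^2+\Psi$ and $U$ has the same normal component as $W$. The temperature is fixed by $\iint(F-M)h=0$. The entropy $S$ of $M$ then obeys the exact identity
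\[
m\theta\dot S=\iint(F-M)P,
\]
where $P$ is a polynomial in $v-U$ which measures the failure of $M$ to be a solution. We choose $U$ and $\Psi$ to make its degree $j$ as small as possible. Then $F-M$ has relative size $\theta^{(j-3)/2}$, and $\dot S$ is of order $\theta^{j-5/2}$. The values $j=2,1,0$ give the three exponents. If $P=0$, then $M$ is one of the exact solutions found by Boltzmann \cite{Bo}.

\section{Specular trajectories in a moving container}\label{S2}

Let $\xi_0$ be a $C^3$ function which is positive exactly in $\Omega_0$ and has nonzero gradient on $\p\Omega_0$. Put $\xi(q,\cdot)=\xi_0\circ\chi(q,\cdot)^{-1}$. The trajectory $Z(s;t,z)=(X,V)(s;t,z)$ through $z=(x,v)$ at time $t$ solves $\dot X=V$, $\dot V=-\nabla\Phi$ and is reflected by \eqref{BC}. A contact with the wall is \emph{transversal} if $(V-W)\cdot\nn\ne0$. The trajectory is \emph{regular} if on each compact time interval it has finitely many contacts, all transversal.

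\begin{lemma}\label{flow}
For every $t$ and almost every $z$ the trajectory is regular, and $Z(s;t,\cdot)$ preserves Lebesgue measure. If $q_n\to q$ in $C^1$ and $\nabla\Phi_n\to\nabla\Phi$ uniformly, then $Z_n(s;t,\cdot)\to Z(s;t,\cdot)$ almost everywhere.
\end{lemma}

\begin{proof}
The quantity $\la V-W\ra$ is unchanged by reflections, and its logarithmic derivative is bounded between them. So $\la V\ra$ changes by a bounded factor in bounded time.

On $\Gamma=\{(t,x,v):x\in\p\Omega(t)\}$ let $\mathrm d\gamma=|(v-W)\cdot\nn|\dd t\dd S_x\dd v$. This is the flux through $\Gamma$ of the divergence-free field $\T$, and it is preserved by $R_{t,x}$. Hence the flow carries $\gamma$ to Lebesgue measure on time slices, and it preserves Lebesgue measure along regular trajectories. By the area formula, the points that reach $\Gamma$ tangentially after finitely many transversal reflections form a null set.

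Let $A_i$ be the set of $z$ with $|v|\le N$ which have at least $i$ transversal reflections in $[t,t+T]$. Their $i$-th points of impact form a subset of $\Gamma$ of $\gamma$-measure $|A_i|$. These subsets are disjoint for different $i$ and lie in a bounded set. Thus $\sum_i|A_i|<\infty$, and almost every $z$ has finitely many reflections. The same holds backward in time. The last assertion follows from the implicit function theorem along a regular trajectory.
\end{proof}

We say that $\T f=g$ holds \emph{in the mild sense} if for all $s<t$ and almost every $z$
\begin{equation}\label{mild}
f(t,z)=f(s,Z(s;t,z))+\int_s^tg(r,Z(r;t,z))\dd r .
\end{equation}
This includes the boundary condition, and all equations below are understood in this way. Let $\varphi$ be $C^1$ and invariant under $R_{t,x}$ at the wall. If the integrals converge absolutely, Lemma \ref{flow} gives
\begin{equation}\label{weak}
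\frac{\mathrm d}{\mathrm dt}\iint f\varphi=\iint(f\,\T\varphi+g\varphi).
\end{equation}

We extend functions by zero outside the container and write $\rightharpoonup$ for local weak-$*$ convergence in $L^\infty$. We use the following averaging lemma \cite{DL}. If $f_n,g_n,G_n$ are bounded in $L^2_{\rm loc}$ and $(\p_t+v\cdot\nabla_x)f_n=g_n+\nabla_v\cdot G_n$ for $(t,x)$ in an open set, then $\int f_n\varphi(v)\dd v$ is relatively compact in $L^2_{\rm loc}$ of that set for each $\varphi\in C_c^\infty(\R^3)$.

\begin{lemma}\label{stab}
Let $q_n,\Phi_n$ converge as in Lemma \ref{flow} on a compact time interval. Let $\T_nf_n=g_n$, where $f_n$ and $g_n$ are uniformly bounded on bounded sets and $g_n\rightharpoonup g$. Then, along a subsequence, $f_n(t)\rightharpoonup f(t)$ for every $t$, and $\T f=g$. Moreover $\int f_n\varphi\dd v\to\int f\varphi\dd v$ in $L^1_{t,x}$ for all $\varphi\in C_c(\R^3)$.
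\end{lemma}

\begin{proof}
By \eqref{weak}, $\iint f_n\varphi$ is equicontinuous in $t$ for test functions supported in the interior. This gives the subsequence. Multiply \eqref{mild} by $\varphi\in C_c$, integrate, and change variables so that the flow acts on $\varphi$. By Lemma \ref{flow}, $\varphi\circ Z_n\to\varphi\circ Z$ in $L^1$, so we may pass to the limit. The averaging lemma gives the last claim in the interior, and a thin layer near the wall contributes little because $f_n$ is bounded.
\end{proof}

The next lemma is a version of Boltzmann's classification \cite{Bo,De}. We write $\nabla^sb$ for the symmetric part of $\nabla b$. Recall that on a connected open set, $\nabla^sb$ is a constant multiple of the identity only if $b$ is a similarity field.

\begin{lemma}\label{rigid}
Let $p=a+b\cdot v-\frac\beta2|v|^2$ have bounded coefficients and satisfy $\T p=0$. Then the coefficients are Lipschitz, $\beta=\beta(t)$, and $b(t,\cdot)$ is a similarity field. Moreover $(b-\beta W)\cdot\nn=0$ on the wall, and
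\begin{equation}\label{macro}
\nabla^sb=\tfrac12\dot\beta I,\qquad \p_tb+\nabla a+\beta\nabla\Phi=0,\qquad \p_ta=b\cdot\nabla\Phi .
\end{equation}
\end{lemma}

\begin{proof}
Comparing powers of $v$ in the interior gives $\nabla\beta=0$ and \eqref{macro} in the sense of distributions. So $b(t,\cdot)$ is a similarity field for almost every $t$. Testing the second equation against fields supported in a small ball shows that the seven coefficients of $b$ are Lipschitz in $t$. Then $\dot\beta$, $\nabla a$ and $\p_ta$ are bounded. Thus $p$ is continuous up to the wall. It is constant along almost every trajectory, so on the wall
\[
0=p(t,x,R_{t,x}v)-p(t,x,v)=-2[(v-W)\cdot\nn]\,[(b-\beta W)\cdot\nn].\qedhere
\]
\end{proof}

\section{Transversality in a frozen container and the triple iteration}\label{S3}

In the next two lemmas $\Omega=\Omega_q$ is at rest, $\Phi=0$, and $\xi=\xi(q,\cdot)$. A tangential contact is \emph{diffractive} if $D^2\xi[V,V]>0$ there. A \emph{ray} is a billiard path which is reflected at transversal contacts and goes straight on at diffractive ones.

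\begin{lemma}\label{noacc}
The contacts of a ray with nonzero speed do not accumulate in finite time.
\end{lemma}

\begin{proof}
Suppose that contacts occur at times $s_i\uparrow0$. Then $X(s)\to x_*\in\p\Omega$. If the boundary is smooth, we take $\xi$ smooth near $x_*$. Let $y=\xi(X)$. On $(s_i,s_{i+1})$ we have $y>0$ and $\ddot y=a:=D^2\xi(X)[V,V]$. By Rolle's theorem, $|\dot y|\le\int_{s_i}^{s_{i+1}}|a|$ there. The jump of $V$ at $s_i$ is at most $C|\dot y(s_i+)|$. Hence $V$ tends to a nonzero vector $V_*$ tangent to the wall at $x_*$, and
\[
|V(s)-V_*|+|X(s)-x_*-sV_*|\le CI(s),\qquad I(s):=\int_s^0|a| .
\]

Let $b(s)=\frac{\mathrm d^2}{\mathrm ds^2}\xi(x_*+sV_*)$. By (H1), $b(s)=b_0|s|^r(1+O(s))$ for $s<0$, with $b_0\neq0$ and an integer $r\ge0$. In the convex case $r=0$. Since $|a-b|\le CI$, Gronwall's inequality gives $I=O(|s|^{r+1})$, and so $a=b_0|s|^r(1+O(s))$. As $y$ is positive between consecutive zeros, $b_0<0$.

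Between contacts $\dot a=D^3\xi(X)[V,V,V]$. This is bounded, and it equals $\dot b+O(|s|^{r+1})$ in the smooth case. In both cases $|\dot a|\le(r/|s|+C)|a|$ for $s$ near $0$. The function $E=\frac12\dot y^2-ay$ is continuous across contacts and positive between them, and
\[
|\dot E|=|\dot a|\,y\le(r/|s|+C)E .
\]
Therefore $E(s)\ge c|s|^r$ with $c>0$. But $E(s_i)\le\frac12I(s_i)^2=O(|s_i|^{2r+2})$, a contradiction.
\end{proof}

For fixed $x\in\overline\Omega$ let $X(s,u)$ be the ray starting at $x$ with velocity $u$. If $x\in\p\Omega$ and $u$ points outward, the ray is reflected at time $0$.

\begin{lemma}\label{pencil}
The following hold for \emph{every} $x\in\overline\Omega$.
\begin{itemize}
\item[(i)] For almost every $u$, the ray $X(s,u)$ is defined for all $s\ge0$.
\item[(ii)] If $E\subset\R^3$ is null, then $X(s,u)\notin E$ for almost every $(s,u)$.
\item[(iii)] For almost every $(s,u)$ such that the ray is regular, $s$ is not a contact time and $\det D_uX(s,u)\ne0$.
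\end{itemize}
\end{lemma}

\begin{proof}
If $x\in\p\Omega$, it suffices to consider $u$ pointing strictly inward. Consider broken lines from $x$ which are reflected transversally at $\p\Omega$ at times $0<s_1<\dots<s_i$, and which ignore the boundary at all other times. By the implicit function theorem, the set of such $(u,s_1,\dots,s_i)$ is a countable union of $C^2$ graphs over open sets of $u$. On each graph the last segment is $X(s,u)=A(u)+sV(u)$, with $A,V\in C^2$. Every segment of every ray is represented in one of these countably many charts.

\emph{Step 1.} We claim that for fixed $s$ the map $u\mapsto(X,V)$ is a Lagrangian immersion. It is an immersion because $u$ is recovered smoothly from $(X,V)$ by retracing the line. Next, $V\cdot\mathrm dX=s\,u\cdot\mathrm du$, where $\mathrm d$ acts on $u$. This is clear for $i=0$. If it holds for the segment with velocity $V^-$ which arrives at the $i$-th point of impact $x_i$, then $V^-\cdot\mathrm dx_i=|u|^2\mathrm ds_i+s_i\,u\cdot\mathrm du$. Since $\mathrm dx_i$ is tangent to the wall, we may replace $V^-$ by $V$. Then $X=x_i+(s-s_i)V$ gives the identity for the next segment. Its exterior derivative is $\sum_l\mathrm dV_l\wedge\mathrm dX_l=0$, which proves the claim.

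In particular $DA^{\top}DV$ is symmetric. For $\zeta\in\mathbb C^3\setminus\{0\}$ it follows that
\[
|(DA+\sqrt{-1}\,DV)\zeta|^2=|DA\,\zeta|^2+|DV\zeta|^2>0 .
\]
So for each $u$ the polynomial $s\mapsto\det(DA+sDV)$ is not identically zero. In each chart, therefore, $\det D_uX\ne0$ outside a null set of $(s,u)$, and preimages of null sets under $X$ are null.

\emph{Step 2.} In a chart let $y(s,u)=\xi(X(s,u))$. We show that the set $\{y=y_s=y_{ss}=0\}$ projects to a null set of $u$. The functions $\xi(x)$ and $v\cdot\nabla\xi(x)$ have Poisson bracket $|\nabla\xi|^2\neq0$ at the wall. So their differentials cannot both vanish on a Lagrangian plane, and at each point of our set $\nabla_uy\ne0$ or $\nabla_uy_s\ne0$. In the first case the point lies on the $C^1$ hypersurface $\{y=0\}$, and it is a critical point of the projection to $u$ because $y_s=0$. In the second case the same holds for $\{y_s=0\}$, because $y_{ss}=0$. Sard's theorem for $C^1$ maps between three-dimensional manifolds gives the claim.

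Hence, for almost every $u$, each tangential contact has $y_{ss}\ne0$. Since the ray arrives from inside, $y_{ss}>0$, and the contact is diffractive. With Lemma \ref{noacc} this proves (i). Step 1 now gives (ii). It also gives (iii), because near a regular ray the chart coincides with the true flow.
\end{proof}

Consider a sequence $(q_n,\Phi_n)$ defined on $[-T_n,0]$, with $T_n\to\infty$. We say that it \emph{freezes at $q_*$} if $q_n(0)\to q_*$ and $|\dot q_n|+|\ddot q_n|+\|\Phi_n\|_{C^2}\to0$ uniformly on bounded intervals. Functions $N_n(t)\ge0$ are \emph{asymptotically bounded} if
\[
\sup_T\ \limsup_n\ \sup_{[-T,0]}N_n<\infty .
\]

\begin{proposition}\label{triple}
Let $(q_n,\Phi_n)$ freeze at $q_*$. Let $\phi_n(t,x)\ge0$ be such that $\|\phi_n(t)\|_\infty$ is asymptotically bounded and $\phi_n\to0$ in $L^1_{t,x}$ on bounded time intervals. Suppose that for each $\e>0$ there is $N$ such that, for every $T$ and all large $n$,
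\begin{equation}\label{iter}
\phi_n(t,x)\le\e+N\int_0^N\int_{|u|\le N}\phi_n\big(t-s,X_n(t-s;t,x,u)\big)\dd u\dd s
\end{equation}
for almost every $(t,x)$ with $t\in[-T,0]$. Then $\phi_n\to0$ in $L^\infty_{t,x}$ on bounded time intervals.
\end{proposition}

\begin{proof}
We first remove null sets. For each $n$ choose a null set $E_0$ of points $(t,x)$ outside which three properties hold: the bounds on $\phi_n$, the countably many instances of \eqref{iter} that we need, and regularity of the trajectory for almost every $u$. Let $E_{i+1}$ be the set of $(t,x)$ from which a set of $(s,u)$ of positive measure is carried into $E_i$. These sets are null by Lemma \ref{flow} and Fubini's theorem. Redefine $\phi_n=0$ on their union. Outside the union, this changes neither side of \eqref{iter}.

By compactness it is enough to show that $\phi_n(t_n,x_n)\to0$ whenever $t_n$ is bounded, $(t_n,x_n)$ lies outside the union, and $x_n\to x\in\overline{\Omega_{q_*}}$. Write $X_n(s,u)=X_n(t_n-s;t_n,x_n,-u)$, and let $X(s,u)$ be the ray from $x$ in $\Omega_{q_*}$. Call $x\in\Omega_{q_*}$ \emph{good} if this ray is regular for almost every $u$. Almost every point is good, by Lemma \ref{flow}.

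\emph{Step 1: $x$ is good.} By Lemma \ref{pencil}(iii), for almost every $(s,u)$ the ray is regular, $s$ is not a contact time, and $D_uX$ is invertible. Near such a point $X_n\to X$ in $C^1$. Indeed, the free flows, the functions $\xi(q_n(t),x)$ and the reflection maps converge in $C^1$, and hence so do the finitely many hitting times. On a small neighborhood, therefore, the maps $(s,u)\mapsto(t_n-s,X_n(s,u))$ are injective with Jacobian bounded below, for all large $n$. The integral in \eqref{iter} over this neighborhood tends to zero, because $\phi_n\to0$ in $L^1$. Finitely many such neighborhoods cover the domain of integration up to a set of arbitrarily small measure. Thus $\limsup\phi_n(t_n,x_n)\le\e$ for every $\e$.

\emph{Step 2: $x$ is arbitrary.} We claim that $X_n(s,u)\to X(s,u)$ for all $s$ and almost every $u$. By Lemma \ref{pencil}(i), it suffices to pass through one contact at a time. Transversal contacts, including one at time $0$, are handled by the implicit function theorem.

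Consider a short time interval around a diffractive contact. The function $y_n=\xi(q_n(t_n-s),X_n)$ satisfies $\ddot y_n\ge c>0$ between reflections, as long as position and velocity stay near those of the contact. Until its first contact in the interval, $X_n$ is asymptotically the straight segment $X$. So that contact, if there is one, occurs at a time tending to the time of tangency, and the jump in velocity tends to zero. Afterwards $\dot y_n\ge0$ and $y_n$ is strictly convex, so there is no second contact in the interval. This proves the claim.

By Lemma \ref{pencil}(ii), $X(s,u)$ is good for almost every $(s,u)$. Step 1, applied to the points $(t_n-s,X_n(s,u))$, shows that the integrand in \eqref{iter} tends to zero almost everywhere. Dominated convergence completes the proof.
\end{proof}

\section{The linearized equation}\label{S4}

A \emph{frame} is a pair of $C^1$ functions $(U,\Psi)$ of $(t,x)$, where $U$ is a vector field with $(U-W)\cdot\nn=0$ on the wall and $\Psi$ is a scalar. Given a frame and a positive $C^1$ function $\theta(t)$, we set
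\[
c=v-U,\qquad h=\tfrac12|c|^2+\Psi,\qquad M=\frac{m\,e^{-h/\theta}}{\iint e^{-h/\theta}},\qquad w=\theta^{3/2}\la c/\sqrt\theta\ra^k .
\]
The functions $h$, $M$ and $w$ are invariant under $R_{t,x}$. We use the norms and the thermal time
\[
\|f\|=\|wf\|_{L^\infty_{x,v}},\qquad \|g\|_*=\big\|(\theta+|c|^2)^{-1/2}g\big\|,\qquad \tau(t)=\int_0^t\sqrt\theta .
\]
The distance from a frozen problem is measured by
\[
\fe=\frac{|\dot q|+\|U\|_{C^1}}{\theta^{1/2}}+\frac{|\ddot q|+\|\p_tU\|_\infty+\|\Phi\|_{C^2}+\|\Psi\|_{C^1}}{\theta}+\frac{\|\p_t\Psi\|_\infty+|\dot\theta|}{\theta^{3/2}},
\]
where the $C^1$ and $C^2$ norms are spatial. Under \eqref{scale} we divide $U$ by $\sqrt{\theta_*}$, and $\Psi$ and $\theta$ by $\theta_*$. Then $\|f\|$, $\|g\|_*$, $\fe$ and increments of $\tau$ are unchanged. To \emph{rescale at $t_*$} means to apply \eqref{scale} with $\theta_*=\theta(t_*)$.

In this section $k>6$, and we study
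\begin{equation}\label{lin}
\T f=\LL_Mf+g,\qquad \LL_Mf=K_Mf-\nu[M]f,\qquad K_Mf=2Q_+(M,f)-M\nu[f].
\end{equation}
Note that $\LL_Mf=Q(M,f)+Q(f,M)$, since $Q_+$ is symmetric. The \emph{frozen equation} at $q$ is the case of a resting container with $\Phi=\Psi=0$, $U=0$ and $\theta=1$. Then $M=\mu_q$.

\begin{lemma}\label{coll}
Let $\fm=\la v\ra^{-k}$, $\fg=e^{-3|v|^2/8}$, $\nu=\nu[\mu]$ and $|K|f=2Q_+(\mu,f)+\mu\,\nu[f]$.
\begin{itemize}
\item[(a)] $Q_+(\fm,\fm)+\nu[\fm]\fm\le C\la v\ra\fm$.
\item[(b)] There are $\eta<1$ and $N_0$ such that $|K|\fm\le\eta\nu\fm$ and $|K|\fg\le\eta\nu\fg$ for $|v|\ge N_0$.
\item[(c)] $K_\mu$ has a kernel $\mathbf k(v,u)$ which is continuous for $u\ne v$ and satisfies $|\mathbf k|\le C(|u-v|^{-1}+|u-v|)$.
\end{itemize}
\end{lemma}

\begin{proof}
The Carleman representation is
\[
Q_+(F,G)(v)=2\int_{\R^3}\frac{G(u)}{|u-v|}\int_{E(v,u)}F\dd S\dd u,
\]
where $E(v,u)$ is the plane through $v$ orthogonal to $u-v$. It is symmetric in the two precollisional velocities. The distance $\varrho$ from this plane to the origin satisfies $|v|^2-|u|^2\le\varrho^2\le|v|^2$.

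One of the precollisional velocities has length at least $|v|/\sqrt2$, and by symmetry we may assume it is the one in the plane. The corresponding part of the plane integral of $\fm$ is at most $C\la v\ra^{2-k}$. Also $\int\fm(u)|u-v|^{-1}\dd u\le C\la v\ra^{-1}$. This gives (a).

The plane integral of $\fm$ equals $\frac{2\pi}{k-2}(1+\varrho^2)^{1-k/2}$. By dominated convergence, $2Q_+(\fm,\mu)\sim\frac{8\pi}{k-2}|v|^{1-k}$ as $|v|\to\infty$. Since $\nu\sim2\pi|v|$, the ratio $|K|\fm/(\nu\fm)$ tends to $4/(k-2)<1$. The plane integral of $\fg$ is at most $C\fg(v)/\fg(u)$, so $|K|\fg\le C\fg$. This gives (b).

Finally, $\mathbf k=4(2\pi)^{-1/2}|u-v|^{-1}e^{-\varrho^2/2}-2\pi\mu(v)|u-v|$, which gives (c).
\end{proof}

By (a), $\|Q_+(f,\tilde f)\|_*+\|\nu[f]\tilde f\|_*\le C\|f\|\|\tilde f\|$.

We next record the basic Duhamel inequality. If $\fe\le1$, then $M=\rho\,\theta^{-3/2}\mu(c/\sqrt\theta)$ with $\rho$ between two positive constants, and $\nu[M]=\rho\sqrt\theta\,\nu(c/\sqrt\theta)$. From $\T c=-\nabla\Phi-\p_tU-(v\cdot\nabla)U$ we get $|\T\log w|\le C\fe\sqrt\theta$. By (b), $w|K_Mf|\le\eta\,\nu[M]\|f\|$ for $|c|\ge N_0\sqrt\theta$. For the remaining velocities put
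\[
\mathcal K[f](t)=\esssup_{x,\ |c|\le N_0\sqrt\theta}\ \theta^{-1/2}w|K_Mf|\le C\|f(t)\| .
\]
Suppose that $(\T+a\,\nu[M])f=K_M\tilde f+g$, where $\fe$ and the function $|a-1|$ are small. Along a trajectory, $wf$ is damped at the rate $a\,\nu[M]-\T\log w$, which is $\nu[M]$ up to a factor close to $1$. Integrating, we find $\eta_1<1$ and $\nu_0>0$ such that, with $\Delta=\tau(t)-\tau(s)\ge0$,
\begin{equation}\label{duh}
\|f(t)\|\le e^{-\nu_0\Delta}\|f(s)\|+\sup_{[s,t]}\big(\eta_1\|\tilde f\|+C\|g\|_*\big)+C\min\{1,\Delta\}\esssup_{[s,t]}\mathcal K[\tilde f].
\end{equation}
For small $\Delta$ the map $\tilde f\mapsto f$ is therefore a contraction. So the initial value problem for \eqref{lin} is uniquely solvable, and by iteration
\begin{equation}\label{loc}
\|f(t)\|\le C^{1+\Delta}\Big(\|f(s)\|+\sup_{[s,t]}\|g\|_*\Big).
\end{equation}

From now on a \emph{freezing sequence} also carries frames and functions $\theta_n$, with $\theta_n(0)=1$ and $\fe_n\to0$ uniformly on bounded intervals. Then $\theta_n\to1$ locally uniformly. A solution of the frozen equation on $(-\infty,0]$ with $\sup_t\|f(t)\|<\infty$ is called \emph{ancient}.

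\begin{lemma}\label{compact}
Let $f_n$ solve \eqref{lin} with source $g_n$ along a freezing sequence. Suppose that $\|f_n\|$ and $\|g_n\|_*$ are asymptotically bounded and that $g_n\rightharpoonup g$.
\begin{itemize}
\item[(a)] Along a subsequence $f_n(t)\rightharpoonup f(t)$ for every $t\le0$, where $f$ is an ancient solution with source $g$.
\item[(b)] If $\|g_n\|_*\to0$ locally uniformly and $f=0$, then $\|f_n(0)\|\to0$ along this subsequence.
\end{itemize}
\end{lemma}

\begin{proof}
Write $K_n=K_{M_n}$. By Lemma \ref{coll}(c), its kernel converges to that of $K_{\mu_{q_*}}$ in $L^1(\la u\ra^{-k}\mathrm du)$, uniformly for bounded $(t,x,v)$. So $\LL_{M_n}f_n$ converges weakly whenever $f_n$ does, and (a) follows from Lemma \ref{stab}.

For (b), the last part of Lemma \ref{stab} gives $K_nf_n\to0$ in $L^1_{\rm loc}$. Let $\phi_n=\int|f_n|\dd v$. By Lemma \ref{coll}(c), for all $N$ and $\e'>0$,
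\begin{equation}\label{interp}
\sup_{|v|\le N+1}|K_nf_n|\le\e'\|f_n\|+C_{N,\e'}\phi_n .
\end{equation}
Apply the Duhamel formula over a time $N$ to the velocities $|u|\le N$, and bound the others by the weight. For $t\in[-T,0]$ and large $n$ we get
\[
\phi_n(t,x)\le C\big(N^{3-k}+N^3e^{-\nu_0N}\big)+o(1)+\int_0^N\int_{|u|\le N}|K_nf_n|\big(t-s,Z_n(t-s;t,x,u)\big)\dd u\dd s,
\]
where $C$ does not depend on $T$ or $N$. The velocities along these trajectories stay below $N+1$. Integrating in $(t,x)$ and using Lemma \ref{flow}, we see that $\phi_n\to0$ in $L^1$ on bounded time intervals. Inserting \eqref{interp}, with $N$ large and then $\e'$ small, we obtain \eqref{iter}.

By Proposition \ref{triple}, $\phi_n\to0$ in $L^\infty$. By \eqref{interp}, the same is true of $\mathcal K[f_n]$. Let $A=\sup_T\limsup_n\sup_{[-T,0]}\|f_n\|$, which is finite. Using \eqref{duh} with $s=t-N$ we get $A\le(e^{-\nu_0N}+\eta_1)A$ for every $N$. Hence $A=0$.
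\end{proof}

\begin{lemma}\label{liouville}
Let $f$ be an ancient solution with source $|g|\le C\fg$. Then $|f|\le C'\fg$. If $g=0$ and $\iint f=\iint|v|^2f=0$, then $f=0$.
\end{lemma}

\begin{proof}
The speed is constant along frozen trajectories, and the functions $|K|\fm$ and $|K|\fg$ are radial. Apply the Duhamel formula on $(-\infty,t]$ together with Lemma \ref{coll}(b). If $A$ is large, a bound $|f|\le A\fg+A_1\fm$ implies $|f|\le A\fg+\eta A_1\fm$ for $|v|\ge N_0$. For $|v|\le N_0$ we have $|f|\le A\fg$ if $A$ is large. Iteration gives $|f|\le A\fg$.

Now let $g=0$. The quantity $\mathcal E(t)=\iint f^2/\mu$ is bounded. The standard coercivity of the linearized operator \cite{CIP} gives
\[
\mathcal E'=2\iint\frac{f\LL_{\mu_q}f}{\mu}\le-c\iint\frac{|(\mathbf I-\mathbf P)f|^2}{\mu},
\]
where $\mathbf P$ is the orthogonal projection in $L^2(\mu^{-1}\mathrm dv)$ onto the span of $\mu$, $v\mu$ and $|v|^2\mu$. So the last integral is integrable in time.

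Let $f_\infty$ be a limit of $f(\cdot-n)$ given by Lemma \ref{compact}(a). Then $f_\infty=\mathbf Pf_\infty=p\mu$, where $\T p=0$. By Lemma \ref{rigid}, $b$ is a similarity field tangent to the wall, so $b=0$. By \eqref{macro}, $a$ and $\beta$ are constant, and the two moment conditions give $f_\infty=0$. By Lemma \ref{compact}(b), $\|f(-n)\|\to0$ along a subsequence. With the Gaussian bound this gives $\mathcal E(-n)\to0$. Since $\mathcal E$ is nonincreasing, $f=0$.
\end{proof}

\begin{proposition}\label{decay}
There are $\e_0,\lambda_0,C>0$ with the following property. Suppose that $\fe\le\e_0$ on $[0,T]$, and that $f$ is a solution of \eqref{lin} with $\sup_t\|f\|<\infty$ and $\iint f=\iint fh=0$ for all $t\in[0,T]$. Then
\[
\|f(t)\|\le Ce^{-\lambda_0\tau(t)}\|f(0)\|+C\sup_{s\le t}e^{-\lambda_0(\tau(t)-\tau(s))}\|g(s)\|_*,\qquad 0\le t\le T.
\]
\end{proposition}

\begin{proof}
Otherwise there are counterexamples with $\e_0=\lambda_0=1/n$ and $C=n$. After shortening the time interval, we have
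\[
A_n:=\sup_te^{\tau/n}\|f_n\|>n\max\Big\{\|f_n(0)\|,\ \sup_te^{\tau/n}\|g_n\|_*\Big\}.
\]
Choose $t_n$ at which $e^{\tau/n}\|f_n\|\ge A_n/2$. By \eqref{loc}, $\tau(t_n)\to\infty$. Rescale at $t_n$ and divide by $\|f_n(t_n)\|$. Since $|\mathrm d\log\theta/\mathrm d\tau|\le1/n$, a subsequence is a freezing sequence, and in the new variables
\[
\|f_n(0)\|=1,\qquad \|f_n(t)\|\le2e^{|\tau(t)|/n},\qquad \|g_n(t)\|_*\le\tfrac2ne^{|\tau(t)|/n}.
\]
The limit in Lemma \ref{compact}(a) has zero mass and zero energy, so it vanishes by Lemma \ref{liouville}. Then Lemma \ref{compact}(b) contradicts $\|f_n(0)\|=1$.
\end{proof}

\section{A time-dependent container and potential}\label{S5}

In this section $k>7$. We assume \eqref{small} and \eqref{data}, and we use any frame with
\begin{equation}\label{frame}
\sup_t\big(\|U\|_{C^1}+\|\p_tU\|_\infty+\|\Psi\|_{C^1}+\|\p_t\Psi\|_\infty\big)\le\delta .
\end{equation}
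Let $F\ge0$ be a solution in the class of Theorem \ref{T1}. Its mass is conserved, by \eqref{weak}. We write $\la\cdot\ra_M$ for the mean with respect to $M/m$, and $\mathcal V=\la h^2\ra_M-\la h\ra_M^2\ge\frac32\theta^2$. As a function of $\theta$, the mean $\la h\ra_M$ increases from $\inf_{\Omega(t)}\Psi$ to $\infty$, with derivative $\mathcal V/\theta^2$. So we may \emph{define} $\theta(t)$ by
\[
\iint fh=0,\qquad f:=F-M .
\]
By \eqref{weak}, $\theta$ is $C^1$. In the frame $(W,0)$ it is the temperature of Theorem \ref{T1}. With $\HH(F)=\iint F\log F$, the entropy of $M$ per unit mass is
\[
S=-\tfrac1m\HH(M)+\log m-\tfrac32\log(2\pi e)=\tfrac32\log\theta-\int_{\Omega(t)}\tfrac\rho m\log\tfrac\rho m\dd x .
\]
Therefore
\begin{equation}\label{Sbound}
0\le\log(\ell^3\theta^{3/2})-S\le2\|\Psi\|_\infty/\theta .
\end{equation}

With $D_t=\p_t+U\cdot\nabla$, a direct computation gives
\begin{equation}\label{Th}
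\T h+2\alpha h=\big\{\alpha|c|^2-c\cdot(c\cdot\nabla)U\big\}+c\cdot\big(\nabla\Psi-\nabla\Phi-D_tU\big)+\big(D_t\Psi+2\alpha\Psi\big).
\end{equation}
Call the three terms $P_2$, $P_1$ and $P_0$, after subtracting from the last one its mean over $\Omega(t)$. Put $P=P_2+P_1+P_0$. Since $3\alpha$ is the mean of $\operatorname{div}U$, each $P_j$ is orthogonal to $1$ and $|c|^2$ for the measure $\mu(c)\dd x\dd c$. The size of the driving in this frame is
\[
\fd(t)=\sum_{j=0}^2\theta^{(j-3)/2}\sup_{x\in\Omega(t),\,|c|=1}|P_j| .
\]
Finally, the entropy dissipation is
\[
\mathcal D(F)=\frac14\iint\int_{\R^3}\int_{\mathbb S^2}|(v-u)\cdot\omega|\,\big(F(u')F(v')-F(u)F(v)\big)\log\frac{F(u')F(v')}{F(u)F(v)}\dd\omega\dd u .
\]

\begin{lemma}\label{ident}
On its interval of existence, $F$ has the following properties, with constants independent of the interval.
\begin{itemize}
\item[(a)] $\HH(F(t))+\int_0^t\mathcal D(F)\le\HH(F_0)$, and $\HH(F(t))$ is nonincreasing.
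\item[(b)] $\theta\ge1/C$ and $|\dot\theta|\le C\delta\theta$. Hence $\fe+\fd\le C\delta\theta^{-1/2}$.
\item[(c)] Let $\Pi$ be the orthogonal projection in $L^2(M\dd x\dd v)$ onto $\{1,h\}^\perp$. Then
\begin{gather}
m\theta\dot S=\iint fP,\label{Sdot}\\
\T f=\LL_Mf+Q(f,f)+\sigma M,\qquad \sigma=\theta^{-1}\Pi P-\theta\dot S\,\frac{h-\la h\ra_M}{\mathcal V}.\label{feq}
\end{gather}
In particular $|\dot S|\le C\sqrt\theta\,\fd\|f\|$ and $\|\sigma M\|_*\le C\fd(1+\|f\|)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $F_\e=F+\e\la v-W\ra^{-k}$. On a bounded time interval, $\T F_\e=Q(F_\e,F_\e)+O(\e\la v\ra^{1-k})$ and $|\log F_\e|\le C(|\log\e|+\log\la v\ra)$ for small $\e$. Integrating $F_\e\log F_\e$ along trajectories gives
\[
\frac{\mathrm d}{\mathrm dt}\HH(F_\e)=-\mathcal D(F_\e)+O(\e|\log\e|).
\]
Integrate between any two times, let $\e\to0$, and use Fatou's lemma.

(b) Since $\iint f\log M=0$, convexity gives $\HH(M)\le\HH(F)\le\HH(F_0)\le C$. Thus $S\ge-C$, and $\theta\ge1/C$ by \eqref{Sbound}. Next,
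\[
m\frac{\mathrm d}{\mathrm dt}\la h\ra_M=\iint F\,\T h=O(\delta\theta).
\]
At fixed $\theta$, the time derivative of $\la h\ra_M=\frac32\theta+\la\Psi\ra_M$ is $O(\delta)$. The derivative in $\theta$ is at least $\frac32$. This gives the bound on $\dot\theta$.

(c) The equation for $f$ holds with $\sigma=-\T\log M$, and $\sigma-\theta^{-1}P$ lies in the span of $1$ and $h$. By \eqref{weak} and $\iint f=\iint fh=0$, we have $\iint\T M=0$ and
\[
\iint h\,\T M=\frac{\mathrm d}{\mathrm dt}\iint Fh-\iint M\,\T h=\iint f\,\T h=\iint fP .
\]
On the other hand $m\dot S=-\iint(1+\log M)\T M=\theta^{-1}\iint h\,\T M$. This proves \eqref{Sdot}. It also shows that $\la\sigma\ra_M=0$ and $\la\sigma h\ra_M=-\theta\dot S$, which determines $\sigma$. The final bounds follow from $|P|\le\theta^{3/2}\fd\,\la c/\sqrt\theta\ra^2$.
\end{proof}

\begin{proposition}\label{global}
If $\delta$ is small, there is a global solution $F\ge0$, unique in the class of Theorem \ref{T1}. For some $\lambda>0$ independent of $\delta$,
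\begin{equation}\label{main}
\|f(t)\|\le C\delta e^{-\lambda t}+C\sup_{s\le t}e^{-\lambda(t-s)}\fd(s).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: local existence.} Suppose that $F(t_0)\ge0$, $\theta(t_0)\ge1/C$ and $\|f(t_0)\|$ is small. Rescale at $t_0$. Let $M_1$ be the Maxwellian with $\theta\equiv1$, and use the corresponding norms. Starting from $F^0=M_1$, solve
\[
(\T+\nu[F^i])F^{i+1}=Q_+(F^i,F^i),
\]
with the given initial value. Then $F^i\ge0$ for all $i$, and $f^i=F^i-M_1$ satisfies
\[
(\T+\nu[F^i])f^{i+1}=K_{M_1}f^i+Q_+(f^i,f^i)-\T M_1 .
\]
Here $\nu[F^i]=(1+O(\|f^i\|))\nu[M_1]$ and $\|\T M_1\|_*\le C\delta$. On an interval of length $\tau_1$, \eqref{duh} gives
\[
\sup\|f^{i+1}\|\le\|f(t_0)\|+C\delta+\big(\eta_1+C\tau_1+C\sup\|f^i\|\big)\sup\|f^i\| .
\]
For a small fixed $\tau_1$, the iterates therefore stay in a ball of radius $C(\|f(t_0)\|+\delta)$. The same estimate for $f^{i+1}-f^i$ shows that the iteration contracts. The limit is a nonnegative solution, and $|\theta-1|\le C(\|f(t_0)\|+\delta)$. In the original variables we have a solution on $[t_0,t_0+\tau_1\theta(t_0)^{-1/2}]$, with
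\[
\|f\|\le C_1(\|f(t_0)\|+\delta).
\]

\emph{Step 2: continuation.} We have $\|f(0)\|\le C\delta$. Suppose that $\|f\|\le A\delta$ on $[0,t_0]$. Step 1 extends the solution, with $\|f\|\le C_1(A+1)\delta$. By Lemma \ref{ident}, Proposition \ref{decay} applies to \eqref{feq} on the longer interval. Since $\theta\ge1/C$, it gives, for some $\lambda>0$,
\[
\|f(t)\|\le C\delta e^{-\lambda t}+C\sup_{s\le t}e^{-\lambda(t-s)}\big(\|f(s)\|^2+\fd(s)\big).
\]
Multiply by $e^{\lambda t}$, take the supremum, and absorb the quadratic term. This gives \eqref{main}, and hence $\|f\|\le C_2\delta$ with $C_2$ independent of $A$. We take $A=C_2$ and then $\delta$ small. Since $|\dot\theta|\le C\delta\theta$, the steps do not shrink to zero in finite time, so the solution is global.

\emph{Step 3: uniqueness.} Let $\tilde F$ be a solution in the stated class which agrees with $F$ up to time $t_0$. By \eqref{mild} and Lemma \ref{coll}(a),
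\[
\|\la v\ra^{k-1}(\tilde F-F)(t)\|_\infty\le C(t-t_0)
\]
for $t$ near $t_0$. So for a short time both solutions are small perturbations of $M_1$ in the norm with exponent $k-1>6$. The difference estimate of Step 1, in this norm, gives $\tilde F=F$ there. The set of times of agreement is closed, by weak continuity in time. Hence $\tilde F=F$.
\end{proof}

Since $|\dot\theta|\le C\delta\theta$, we have $e^{-\lambda(t-s)}\theta(s)^{-a}\le\theta(t)^{-a}$ for $s\le t$ and $0\le a\le\frac32$, if $\delta$ is small. Therefore \eqref{main} has the following consequence:
\begin{equation}\label{size}
\text{if $P$ has degree at most $j$ for all $t$, then}\quad\|f(t)\|\le C\delta\,\theta(t)^{(j-3)/2}.
\end{equation}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
The frame $(W,0)$ satisfies \eqref{frame} with $C\delta$ in place of $\delta$. Apply Proposition \ref{global}, and \eqref{size} with $j=2$.
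\end{proof}

In the setting of \cite{KL} we obtain asymptotic stability, under a much weaker decay assumption on the potential.

\begin{corollary}
In Theorem \ref{T1}, let the container be at rest and let $\Phi=\Phi_0(x)+\Phi_1(t,x)$. Suppose that $\|\Phi_0\|_{C^1}\le\delta$ and $\|\nabla\Phi_1(t)\|_\infty\le\delta(1+t)^{-a}$ with $a>\frac12$. Then, for some $\theta_\infty>0$, $F(t)$ converges in the norm $\|\la v\ra^k\cdot\|_\infty$ to a multiple of $\exp\{-(\frac12|v|^2+\Phi_0)/\theta_\infty\}$.
\end{corollary}

\begin{proof}
In the frame $(0,\Phi_0)$ we have $P=-v\cdot\nabla\Phi_1$. By \eqref{main}, $\|f\|=O((1+t)^{-a})$, and then $\dot S=O((1+t)^{-2a})$. So $S$ converges. Since $S$ is a strictly increasing function of $\theta$ which tends to infinity with $\theta$, the temperature converges too.
\end{proof}

\section{Entropy production and the heating laws}\label{S6}

\begin{lemma}\label{GK}
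Problem \eqref{cell} has a unique solution with $\la v\ra^kf_P$ bounded. It is the only ancient solution with source $P\mu_q$ and with zero mass and energy. The quantity $\G_q(P)$ is nonnegative, and it is continuous in $q$ and in the coefficients of $P$. For the polynomials \eqref{Pj} at a given time:
\begin{itemize}
\item $\G_q(P_2)=0$ if and only if $W\cdot\nn$ is the normal component of a similarity field;
\item $\G_q(P_1)>0$ if $\dot J\ne0$;
\item $\G_q(P_0)>0$ if $P_0\not\equiv0$ on $\Omega_q$.
\end{itemize}
\end{lemma}

\begin{proof}
Solve the frozen equation with source $P\mu_q$ and zero data at time $-n$. The mass and energy remain zero, so Proposition \ref{decay} bounds the solutions uniformly in $n$ and $q$. By Lemma \ref{compact}(a) we obtain an ancient solution. It is unique by Lemma \ref{liouville}, and hence independent of time. The same two lemmas give continuity in $q$ and $P$.

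Since $|f_P|\le C\fg$, the energy identity is valid and gives
\[
m\G_q(P)=-\iint\frac{f_P\,\LL_{\mu_q}f_P}{\mu_q}\ge0 .
\]
Equality holds if and only if $f_P=p\mu_q$ with $p=a+b\cdot v-\frac\beta2|v|^2$. In that case $v\cdot\nabla p=P$, and we compare powers of $v$.

For $P_0$, the terms of degree zero give $P_0=0$. For $P_1$, the linear terms give $\nabla a=-\ell^{-2}\dot J\times x$, and taking the curl gives $\dot J=0$. For $P_2$, the functions $a$ and $\beta$ are constant and $\nabla^s(b+W)=\alpha I$. So $b+W$ is a similarity field. Then $p$ is continuous up to the wall, and the boundary condition gives $b\cdot\nn=0$. Conversely, suppose that a similarity field $B$ has $B\cdot\nn=W\cdot\nn$. Then $\nabla^sB=\alpha I$ by the divergence theorem, and $f_{P_2}=(B-W)\cdot v\,\mu_q$. So $\G_q(P_2)=0$.
\end{proof}

Under \eqref{scale}, the coefficients of $P_j$ are multiplied by $\theta_*^{(j-3)/2}$, and $\dot S$ is multiplied by $\theta_*^{-1/2}$.

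\begin{lemma}\label{response}
Take solutions as in Proposition \ref{global} and rescale them at times $t_n$. Suppose that the result is a sequence that freezes at $q_*$. Suppose also that, for some $\delta_n\to0$, the norms $\|f_n\|/\delta_n$ are asymptotically bounded, and the coefficients of $P^{(n)}/\delta_n$ converge locally uniformly to those of a time-independent polynomial $P_*$. Then, in the rescaled variables,
\[
\dot S_n(0)/\delta_n^2\to\G_{q_*}(P_*).
\]
\end{lemma}

\begin{proof}
The limit $P_*$ is orthogonal to $1$ and $|v|^2$, so $\Pi_nP^{(n)}/\delta_n\to P_*$. By Lemma \ref{ident}, $\dot S_n$ and $\|Q(f_n,f_n)\|_*$ are $O(\delta_n^2)$. Hence, by \eqref{feq}, $f_n/\delta_n$ solves \eqref{lin} with a source converging to $P_*\mu_{q_*}$. By Lemmas \ref{compact}(a) and \ref{GK}, $f_n(0)/\delta_n\rightharpoonup f_{P_*}$. Now pass to the limit in \eqref{Sdot}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T3}}]
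Proposition \ref{global} applies equally on the finite interval $[0,1/\e]$, with $\delta=C\e$. Use the frame $(W,0)$, in which $S=\log(\ell^3\theta^{3/2})$. The coefficients of $P_2$ are $O(\e)$, those of $P_1$ are $O(\e^2)$, and $P_0=0$. Also $\theta(0)=1+O(\e^2)$. By \eqref{size} and \eqref{Sdot}, $\|f\|\le C\e$ and $|\dot S|\le C\e^2$. Therefore
\[
\theta(s/\e)=\theta_s+O(\e),\qquad \theta_s:=\big(|\Omega_{\bar q(0)}|/|\Omega_{\bar q(s)}|\big)^{2/3}.
\]
Fix $s>0$ and apply Lemma \ref{response} at time $s/\e$, with $\delta_n=\e$. The limit polynomial is $\theta_s^{-1/2}$ times the polynomial $P_2$ associated with the velocity $\bar q'(s)$. Undoing the scaling,
\[
\e^{-2}\dot S(s/\e)\to\theta_s^{-1/2}G_{\bar q(s)}(\bar q'(s)).
\]
Integrate in $s$ and use dominated convergence. The last assertion is part of Lemma \ref{GK}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
\emph{Step 1: choice of frame.} In case (A) we use the frame $(W,0)$. Then $P$ has degree two, and its leading part is the $P_2$ of \eqref{Pj}.

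In the other cases we use $(B,\Psi)$, with $\Psi$ from \eqref{eff}. The field $B$ minimizes $\int_{\p\Omega(t)}|(B-W)\cdot\nn|^2$ over similarity fields. The Gram matrix of this problem is smooth in $q$, and it is invertible by (H2). So $B$ is linear in $\dot q$, with coefficients smooth in $q$. The frame is therefore periodic and satisfies \eqref{frame} with $C\delta$ in place of $\delta$. By \eqref{Th} and \eqref{eff}, $P_2=0$ in this frame, while $P_1$ and $P_0$ are given by \eqref{Pj}. So $P$ has degree $j=1$ in case (B) and degree $j=0$ in case (C), and it vanishes in case (D).

By uniqueness, $F$ does not depend on the frame. The temperatures in the two frames differ by $O(\sqrt\theta)$. So we may let $\theta$ denote the temperature in the chosen frame.

\emph{Step 2: case (D).} Here $\fd=0$, so \eqref{main} gives exponential decay of $f$. By \eqref{Sdot} and \eqref{feq}, $\dot S=0$ and $\sigma=0$. So $\T M=0$, and $M$ is a solution. The terms of degree two in $\T\log M=0$ show that $\ell^2\theta$ is constant. Thus $M$ is periodic and has the stated form.

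\emph{Step 3: $\theta\to\infty$ in cases (A)--(C).} Suppose instead that $\theta(t_n)$ is bounded for some $t_n\to\infty$. Then $\HH(F(t_n))\ge\HH(M(t_n))\ge-C$, so $\int_0^\infty\mathcal D(F)<\infty$ by Lemma \ref{ident}(a). Choose integers $i_n$ with $t_n\in[i_nT_0,(i_n+1)T_0]$, and put $F_n(t)=F(t+i_nT_0)$ for $t\in[0,T_0]$. Since $|\dot\theta|\le C\delta\theta$, the temperatures of $F_n$ are bounded, and so is $\la v\ra^kF_n$. The inequality $4(\sqrt a-\sqrt b)^2\le(a-b)\log(a/b)$ and the Cauchy--Schwarz inequality give
\[
|(v-u)\cdot\omega|\,\big(F_n(u')F_n(v')-F_n(u)F_n(v)\big)\to0\quad\text{in }L^1_{t,x,v,u,\omega}.
\]
In particular $Q(F_n,F_n)\to0$ in $L^1$. By Lemma \ref{stab}, a subsequence satisfies $F_n\rightharpoonup F_\infty$ with $\T F_\infty=0$. The velocity averages converge strongly, so $F_n(u)F_n(v)\rightharpoonup F_\infty(u)F_\infty(v)$. Hence $F_\infty(u')F_\infty(v')=F_\infty(u)F_\infty(v)$ almost everywhere.

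A nonnegative solution of this functional equation with finite mass and energy is either zero or a Maxwellian \cite{CIP,Vi}. Since $\|f\|\le C\delta$, the density and temperature of $F_\infty$ are bounded above and below, and its mean velocity is bounded. Therefore $\log F_\infty=a+b\cdot v-\frac\beta2|v|^2$, with bounded coefficients and $\beta\ge c>0$.

By Lemma \ref{rigid}, $b/\beta$ is a similarity field with the same normal component as $W$. So the motion is self-similar, $b=\beta B$, and $\dot\beta=2\alpha\beta$. Write $\log F_\infty=-\beta h'$ with $h'=\frac12|v-B|^2+\Psi'$. Then $\T h'+2\alpha h'=0$. By \eqref{Th}, this means
\[
\nabla\Psi'=\nabla\Phi+D_tB,\qquad D_t\Psi'+2\alpha\Psi'=0 .
\]
The first identity gives $\operatorname{curl}D_tB=0$, so $J$ is constant and $\Psi'-\Psi$ depends only on $t$. The second then shows that $\psi(t,\cdot)$ is constant on $\Omega(t)$. This is case (D), a contradiction.

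\emph{Step 4: the rate.} Let $t_n\to\infty$, with $t_n$ converging to $t_*$ modulo $T_0$, and rescale at $t_n$. Since $\fe\le C\theta^{-1/2}\to0$, we obtain a sequence that freezes at $q(t_*)$. Put $\delta_n=\theta(t_n)^{(j-3)/2}$. By \eqref{size}, $\|f_n\|/\delta_n$ is asymptotically bounded. Bounded intervals of rescaled time shrink to a point in the original time, and the terms of lower degree are smaller by a factor $\theta^{-1/2}$. So $P^{(n)}/\delta_n\to P_j(t_*)$. Lemma \ref{response} and the continuity of $\G$ now give
\[
\dot S(t)=\theta(t)^{j-5/2}\big\{\G_{q(t)}(P_j(t))+o(1)\big\}\qquad\text{as }t\to\infty .
\]
Let $Y=e^{(5-2j)S/3}$. By \eqref{Sbound}, $Y=(\ell^2\theta)^{(5-2j)/2}(1+o(1))$. Hence
\[
\dot Y=\frac{5-2j}3\,\ell^{5-2j}\,\G_{q(t)}(P_j(t))+o(1).
\]
The main term is periodic, with mean $\kappa_j$. So $Y\sim\kappa_jt$, that is, $\ell^2\theta\sim(\kappa_jt)^{2/(5-2j)}$. By Lemma \ref{GK}, the integrand in \eqref{kappa} is continuous, nonnegative and not identically zero. Therefore $\kappa_j>0$.
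\end{proof}

\begin{thebibliography}{99}

\bibitem{AEP} L. Arkeryd, R. Esposito, M. Pulvirenti, The Boltzmann equation for weakly inhomogeneous data, \emph{Comm. Math. Phys.} 111 (1987).

\bibitem{Bo} L. Boltzmann, \"Uber die Aufstellung und Integration von Gleichungen, welche die Molekularbewegung in Gasen bestimmen, \emph{Wien. Ber.} 74 (1876).

\bibitem{BG} M. Briant, Y. Guo, Asymptotic stability of the Boltzmann equation with Maxwell boundary conditions, \emph{J. Differential Equations} 261 (2016).

\bibitem{CIP} C. Cercignani, R. Illner, M. Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.

\bibitem{CDL} S. Chang, R. Duan, S. Liu, On a free boundary problem of the Boltzmann equation, arXiv:2607.24053.

\bibitem{DMO} A. De Masi, S. Olla, Quasi-static hydrodynamic limits, \emph{J. Stat. Phys.} 161 (2015).

\bibitem{De} L. Desvillettes, Convergence to equilibrium in large time for Boltzmann and B.G.K. equations, \emph{Arch. Ration. Mech. Anal.} 110 (1990).

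\bibitem{DL} R. J. DiPerna, P.-L. Lions, Global weak solutions of Vlasov--Maxwell systems, \emph{Comm. Pure Appl. Math.} 42 (1989).

\bibitem{DuL} R. Duan, S. Liu, Uniform shear flow via the Boltzmann equation with hard potentials, arXiv:2210.12340.

\bibitem{DNY} R. Duan, J. Ni, T. Yang, Time-periodic solutions of the Vlasov--Poisson--Boltzmann system with a general external force in $\R^3$, arXiv:2608.05637.

\bibitem{Fe} E. Fermi, On the origin of the cosmic radiation, \emph{Phys. Rev.} 75 (1949).

\bibitem{GRT} V. Gelfreich, V. Rom-Kedar, D. Turaev, Fermi acceleration and adiabatic invariants for non-autonomous billiards, \emph{Chaos} 22 (2012).

\bibitem{GMM} M. P. Gualdani, S. Mischler, C. Mouhot, Factorization of non-symmetric operators and exponential $H$-theorem, \emph{M\'em. Soc. Math. Fr.} 153 (2017).

\bibitem{Guo} Y. Guo, Decay and continuity of the Boltzmann equation in bounded domains, \emph{Arch. Ration. Mech. Anal.} 197 (2010).

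\bibitem{Ha} B. Halpern, Strange billiard tables, \emph{Trans. Amer. Math. Soc.} 232 (1977).

\bibitem{JNV} R. D. James, A. Nota, J. J. L. Vel\'azquez, Long-time asymptotics for homoenergetic solutions of the Boltzmann equation: collision-dominated case, \emph{J. Nonlinear Sci.} 29 (2019).

\bibitem{Ke} B. Kepka, Longtime behavior of homoenergetic solutions in the collision dominated regime for hard potentials, \emph{Pure Appl. Anal.} 6 (2024).

\bibitem{KL} C. Kim, D. Lee, The Boltzmann equation with specular boundary condition in convex domains, \emph{Comm. Pure Appl. Math.} 71 (2018), 411--504.

\bibitem{KL2} C. Kim, D. Lee, Decay of the Boltzmann equation with the specular boundary condition in non-convex cylindrical domains, \emph{Arch. Ration. Mech. Anal.} 230 (2018), 49--123.

\bibitem{KKL} G. Ko, C. Kim, D. Lee, Dynamical billiard and a long-time behavior of the Boltzmann equation in general 3D toroidal domains, arXiv:2304.04530.

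\bibitem{LLZZ} Y. Lei, S. Liu, J. Zhang, H. Zhao, Time-periodic solutions of the Boltzmann equation with soft potentials in $\R^3$, arXiv:2607.04618.

\bibitem{MS} R. B. Melrose, J. Sj\"ostrand, Singularities of boundary value problems I, \emph{Comm. Pure Appl. Math.} 31 (1978).

\bibitem{SA} Y. Shizuta, K. Asano, Global solutions of the Boltzmann equation in a bounded convex domain, \emph{Proc. Japan Acad. Ser. A} 53 (1977).

\bibitem{SC} D. A. Sivak, G. E. Crooks, Thermodynamic metrics and optimal paths, \emph{Phys. Rev. Lett.} 108 (2012).

\bibitem{St} L. Stoyanov, Generalized Hamiltonian flow and Poisson relation for the scattering kernel, \emph{Ann. Sci. \'Ecole Norm. Sup.} 33 (2000).

\bibitem{Vid} I. Vidav, Spectra of perturbed semigroups with applications to transport theory, \emph{J. Math. Anal. Appl.} 30 (1970).

\bibitem{Vi} C. Villani, A review of mathematical topics in collisional kinetic theory, in \emph{Handbook of Mathematical Fluid Dynamics}, Vol. I, North-Holland, 2002.

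\bibitem{YZ} H. Yin, W. Zhao, The global existence and large time behavior of smooth compressible fluid in an infinitely expanding ball, III: the 3-D Boltzmann equation, arXiv:1706.01186.

\end{thebibliography}

\end{document}
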